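\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}

\title[Mixing and joinings of the Pascal adic]{On mixing and joinings of the Pascal adic transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A25; Secondary: 37A05, 37B10}
\keywords{Pascal adic, mixing, partial rigidity, minimal self-joinings, S-adic sequences}

\begin{document}

\begin{abstract}
We prove that the Pascal adic transformation, endowed with the Bernoulli measure of parameter $p$, is mixing and has two-fold minimal self-joinings for every $p$ outside a set of Hausdorff dimension zero. Correlations of cylinder functions decay at least like a negative power of the logarithm of time. For these parameters the system is prime, commutes only with its powers, and is disjoint from its inverse and from the Pascal system of every other parameter. The main tool is a non-concentration estimate for the spectrum of each Kakutani-Rokhlin tower, which we derive from arithmetic properties of binomial coefficients.
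\end{abstract}
\maketitle

\section{Introduction}

A measure preserving system $(X,\mu,T)$ is \emph{mixing} if $\mu(A\cap T^{-t}B)\to\mu(A)\mu(B)$ for all measurable sets $A,B$. It has \emph{two-fold minimal self-joinings} if every ergodic $T\times T$-invariant measure with both marginals $\mu$ is either $\mu\otimes\mu$ or is carried by the graph of a power of $T$. The second notion is due to Rudolph \cite{Ru}. A mixing system with this property has no nontrivial proper factor and commutes only with its powers. Mixing rank one systems are examples \cite{Ki}.

For systems given by a simple combinatorial rule, mixing usually fails. This is the case for substitutions \cite{DK}, interval exchanges \cite{Kat} and subshifts of non-superlinear complexity \cite{Cr}. The common obstruction is \emph{partial rigidity}: along some sequence of times, a fixed proportion of every set returns to that set (see \cite{Da}). Donoso, Maass and Radi\'c \cite{DMR} expressed the best such proportion, the partial rigidity rate, as the mass of the trajectories through Kakutani-Rokhlin towers that close up at a common time (see also \cite{Ra}). They asked how to recognize, in the opposite direction, the directive sequences whose $\cS$-adic subshifts carry a mixing measure.

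Their formula suggests looking at directive sequences where the mass is shared by a growing number of towers with unrelated heights. The classical one is $\sigma_n(k)=k\,(k-1)$, from the alphabet $\{0,\ldots,n+1\}$ to the alphabet $\{0,\ldots,n\}$, where letters out of range are erased. Its heights are the binomial coefficients. Its Bratteli-Vershik model is the \emph{Pascal adic transformation} of $X=\{0,1\}^{\mathbb N}$,
\[
T(0^a1^b\,10\,x)=1^b0^a\,01\,x\qquad(a,b\geq0,\ x\in X),
\]
which goes back to Hajian, Ito and Kakutani \cite{HIK} and to Vershik \cite{V1}. The non-atomic ergodic measures are the Bernoulli measures $\mu_p$, $0<p<1$, where the digit $1$ has probability $p$.

Vershik conjectured that these systems are weakly mixing. They are known to be totally ergodic \cite{AP} and loosely Bernoulli \cite{JR}. The associated subshift has cubic complexity and is topologically weakly mixing \cite{MP}, and a variant with spacers is weakly mixing \cite{Kan}. An argument for the conjecture was sketched in \cite{V2}, but the later survey \cite{V3} states that a proof is still absent. We know of no earlier result on the joinings of these systems, or on whether they are isomorphic to each other.

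We settle the questions of mixing, joinings and isomorphism for all \emph{admissible} parameters. Admissibility is a Diophantine condition (Definition \ref{def:adm}) which fails only on a set of Hausdorff dimension zero (Lemma \ref{lem:adm}).

\begin{thmintro}\label{thm:A}
Let $p$ be admissible. Then $(X,\mu_p,T)$ is mixing, and in particular its partial rigidity rate is zero. More precisely, there is $c=c(p)>0$ such that, for all functions $f,g$ depending on finitely many coordinates and all $t\geq2$,
\[
\Big|\int f\circ T^t\cdot g\,d\mu_p-\int f\,d\mu_p\int g\,d\mu_p\Big|\leq C(p,f,g)\,(\log t)^{-c}.
\]
\end{thmintro}

\begin{thmintro}\label{thm:B}
Let $p$ be admissible and let $p'\in(0,1)$ be arbitrary. Let $\lambda$ be an ergodic joining of $(X,\mu_p,T)$ and $(X,\mu_{p'},T)$ other than the product measure. Then $p'=p$ and $\lambda$ is carried by the graph of a power of $T$.
\end{thmintro}

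Thus, for admissible $p$, the system has two-fold minimal self-joinings. It is prime, it has no roots, and it is disjoint from every other Pascal system. Exchanging the digits $0$ and $1$ conjugates $(X,\mu_p,T^{-1})$ to $(X,\mu_{1-p},T)$, so it is also disjoint from its inverse. We stress that algebraic numbers, and $1/2$ among them, are not admissible, and that our proof exhibits no explicit admissible number.

Both theorems come from one estimate, Theorem \ref{thm:main}: the Fourier transform of a function along a tower has little mass on any sparse set of frequencies. The twisted sums we use, and their control by the Erd\H os-Kahane method \cite{Er,Kah}, are modeled on the work of Bufetov and Solomyak on substitutions \cite{BS}. A Pascal tower of level $n$ is approximately self-similar \cite{JRV}, but only over about $\log n$ levels. Beyond that range we use an arithmetic argument, which shows that a number whose multiples by many neighboring binomial coefficients are small modulo one is very close to a rational of a special kind.

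\textbf{Organization.} Section \ref{sec:prel} contains the notation, the basic inequalities and the definition of admissibility. The arithmetic is done in Section \ref{sec:arith} and the main estimate is proved in Section \ref{sec:main}. Sections \ref{sec:mixing} and \ref{sec:joinings} prove Theorems \ref{thm:A} and \ref{thm:B}, and are independent of each other. Some open questions close the paper.

\section{Preliminaries}\label{sec:prel}

We write $q=1-p$ and $e(\xi)=e^{2\pi i\xi}$, and $\|\xi\|$ is the distance from $\xi$ to $\Z$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Kakutani-Rokhlin towers}
A \emph{vertex} is a pair $v=(j,k)$ with $0\leq k\leq j$. Its \emph{level} is $j$ and its \emph{height} is $h(v)=\binom jk$. We set $h(j,k)=0$ for other values of $k$. For $x\in X$ put
\[
k_j=x_1+\cdots+x_j,\qquad v_j=(j,k_j),\qquad r_j=\sum_{i\leq j}x_i\,h(i-1,k_i).
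\]
The map $r_j$ enumerates the words of length $j$ with $k$ ones by $0,\ldots,h(j,k)-1$. Unless $r_j$ is maximal, $T$ adds one to $r_j$ and changes neither $v_j$ nor the coordinates after $j$. So $\{v_j=v\}$ is a tower of height $h(v)$. The tower $(j,k)$ consists of a copy of $(j-1,k)$ followed by a copy of $(j-1,k-1)$, its \emph{children}.

For $v$ of level $n$, let $\PP_v$ be $\mu_p$ conditioned on $v_n=v$. Under $\PP_v$ the path $v_n,v_{n-1},\ldots$ is a Markov chain, which goes \emph{down} from $(j,k)$ to $(j-1,k-1)$ with probability $k/j$ and to $(j-1,k)$ otherwise. Each step multiplies the height by the probability of that step. The \emph{cone} below $(j,k)$ is $\{(j-i,k-l):0\leq l\leq i\leq j\}$. A vertex $(n,k)$ is \emph{central} if $|k/n-p|\leq n^{-1/3}$.

\subsection{Twisted sums}
Let $f$ be a real function of the first $n_0$ coordinates with $|f|\leq1$. For $v$ of level at least $n_0$, let $f_v(r)$ be its value on floor $r$ of the tower $v$, extended by zero to $r\in\Z$. Put
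\[
F_v(\xi)=\sum_r f_v(r)e(r\xi),\qquad \varphi_v=F_v/h(v).
\]
By the large sieve inequality \cite{Mo}, if $\Lambda\subset\R/\Z$ is $1/h(v)$-separated, then
\begin{equation}\label{eq:sieve}
\sum_{\xi\in\Lambda}|\varphi_v(\xi)|^2\leq2.
\end{equation}

We go down from level $n$ two levels at a time. For $j\equiv n\pmod2$ set
\[
H_j=h(j-2,k_j-1),\qquad
\chi_j(\xi)=\begin{cases}|\cos(\pi\xi H_j)|&\text{if }x_{j-1}\neq x_j,\\ 1&\text{otherwise,}\end{cases}
\]
and $\Pi_j=\chi_n\chi_{n-2}\cdots\chi_{j+2}$. A \emph{stopping level} is a random level $\tau\geq n_0$, with $\tau\equiv n\pmod2$, such that $\{\tau=j\}$ depends only on $x_{j+1},\ldots,x_n$.

\begin{lemma}\label{lem:swap}
Let $v$ have level $n$ and let $\tau$ be a stopping level.
\begin{enumerate}[label=\roman*)]
\item $|\varphi_v(\xi)|\leq\E_v\big[\Pi_\tau(\xi)\,|\varphi_{v_\tau}(\xi)|\big]$.
\item Suppose that disjoint ranges of levels are selected, each on the basis of the path above it. Suppose that the product of the $\chi_j$ over each selected range has conditional expectation at most $1-c$. Then the expectation of $\Pi_\tau$, restricted to the event that at least $N$ selected ranges lie above $\tau$, is at most $(1-c)^N$.
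\end{enumerate}
\end{lemma}

\begin{proof}
The tower $(j,k)$ consists of $(j-2,k)$, two consecutive copies of $(j-2,k-1)$, and $(j-2,k-2)$. The two equal copies contribute to $F_{(j,k)}$ a term of modulus $2|\cos(\pi\xi H_j)|\,|F_{(j-2,k-1)}|$. Hence $\Pi_j|\varphi_{v_j}|$ is a submartingale as $j$ decreases, and i) is optional stopping. For ii), keep only the factors in the first $N$ selected ranges and condition successively on the path above each of them.
\end{proof}

\subsection{Admissible parameters}
Split a sequence of digits into consecutive pairs. Let $Y_i$ be $q^{-2}$, $(pq)^{-1}$ or $p^{-2}$ according as the $i$th pair contains zero, one or two ones. Let $Y^*=\min(p,q)^{-2}$.

\begin{definition}\label{def:adm}
A word of length $2m$ is \emph{$\rho$-good} if, for every $A\in[1,2Y^*]$, at least $\rho m$ indices $1\leq i\leq m$ satisfy $\|AY_1\cdots Y_i\|\geq\rho$. The parameter $p$ is \emph{admissible} if it is transcendental and there is $\rho>0$ such that, for all large $m$, the $\rho$-good words of length $2m$ have $\mu_p$-measure at least $1-e^{-\rho m}$.
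\end{definition}

\begin{lemma}\label{lem:adm}
The non-admissible parameters form a set of Hausdorff dimension zero.
\end{lemma}

\begin{proof}
This is the Erd\H os-Kahane argument. Fix a compact interval $I\subset(0,1)\setminus\{1/2\}$ and a word $w$ of length $2m$. For $p\in I$ let $a_i=AY_1\cdots Y_i$, and let $N_i$ be a nearest integer. Each of $q^{-2},(pq)^{-1},p^{-2}$ has nonvanishing derivative on $I$, so $a_{i+2}/a_{i+1}$ is a smooth function of $a_{i+1}/a_i$. Thus $a_{i+2}=\Psi(a_i,a_{i+1})$, where $w$ selects $\Psi$ among nine functions, which extend to Lipschitz functions on $\R^2$. Therefore
\[
|N_{i+2}-\Psi(N_i,N_{i+1})|\leq C\max(\|a_i\|,\|a_{i+1}\|,\|a_{i+2}\|).
\]
Given $N_i$ and $N_{i+1}$, there are boundedly many choices for $N_{i+2}$. There is only one if $\rho$ is small and the three distances are less than $\rho$. So the pairs $(p,A)$ with fewer than $\rho m$ distances $\|a_i\|\geq\rho$ produce at most $Ce^{\beta m}$ sequences $(N_i)$, where $\beta\to0$ as $\rho\to0$. The quotient $N_m/N_{m-1}$ determines $p$ up to $Ce^{-c_Im}$, where $c_I>0$ depends only on $I$.

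Divide $I$ into cells of length about $e^{-c_Im}$. The parameters for which $w$ is not $\rho$-good meet at most $Ce^{\beta m}$ cells. Grouping the words by their number of ones gives $\sum_w\sup_p\mu_p[w]\leq2m+1$. Hence at most $Cme^{(\beta+\rho)m}$ cells contain a parameter for which the words that are not $\rho$-good have measure greater than $e^{-\rho m}$. A transcendental non-admissible $p\in I$ lies in such a cell for infinitely many $m$. So these parameters have dimension at most $(\beta+\rho)/c_I$, and we let $\rho\to0$.
\end{proof}

\section{Multiples of binomial coefficients modulo one}\label{sec:arith}

In this section $p\in(0,1)$ and $\gamma\in(0,1/20)$ are fixed, constants may depend on both, and $n$ is large. Put
\[
\kappa=\min(p,q)/4,\qquad V=2\lfloor n^\gamma\rfloor,\qquad W=\lfloor n^{2\gamma}\rfloor .
\]

\subsection{Boxes of small values}
We write $Q_R$ for the box $|j-j_0|\leq R$, $|k-k_0|\leq R$ around a given center.

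\begin{lemma}\label{lem:box}
Let $R\geq n^{\gamma/20}$, and suppose that $j\leq n$ and $\min(k,j-k)\geq\kappa j$ on $Q_R$. If $\|\xi h\|<1/3$ on $Q_R$, then there is $\zeta\in\Q$ such that $\zeta h\in\Z$ and $|\xi-\zeta|h\leq1/n$ on $Q_{R/2}$.
\end{lemma}

\begin{proof}
For an array $u$ put $\mathsf Su(j,k)=u(j,k-1)$, $\mathsf Uu(j,k)=u(j+1,k)$, and
\[
\mathsf D=1+\mathsf S+\mathsf S^2,\qquad \mathsf Bu(j,k)=k\,u(j,k)-j\,u(j-1,k-1).
\]
Pascal's rule reads $\mathsf Uu=(1+\mathsf S)u$. A direct computation shows that $\mathsf B$ preserves this rule and that $\mathsf Bh=0$. Write $\xi h=z+\theta$ on $Q_R$, with $z$ integral and $|\theta|<1/3$. Then $(\mathsf U-1-\mathsf S)z$ is an integer of modulus less than one, so $z$ and $\theta$ obey Pascal's rule. So does $w=\mathsf Bz=-\mathsf B\theta$, which is integral and bounded by $n$.

\medskip\noindent\underline{Claim 1:} $\mathsf D^Mw=0$ on $Q_{0.95R}$ for some $M=O(\log n)$.

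Consider the quotient of the Banach algebra $\ell^1(\Z^2)$, generated by $\mathsf S^{\pm1}$ and $\mathsf U^{\pm1}$, by the closed ideal generated by $\mathsf U-1-\mathsf S$. Its characters correspond to the complex numbers $\omega$ with $|\omega|=|1+\omega|=1$, that is, $\omega=e(\pm1/3)$. They annihilate $\mathsf D$, which therefore has spectral radius zero. (Multiplying by a polynomial that vanishes at these points is a device from the theory of algebraic actions \cite{LSV}.) So there are $s\geq1$ and Laurent polynomials $\mathsf E,\mathsf G$ with
\[
\mathsf D^s=\mathsf E+(\mathsf U-1-\mathsf S)\mathsf G,\qquad\|\mathsf E\|_{\ell^1}\leq1/2.
\]
Then $|\mathsf D^{sm}w|=|\mathsf E^mw|\leq2^{-m}n$ at distance at least $Cm$ from the boundary of the box. This integer vanishes when $2^m>n$.

\medskip\noindent\underline{Claim 2:} On $Q_{0.9R}$ we have $w=\mathsf Bu$, where $u$ obeys Pascal's rule and $\mathsf D^Mu=0$.

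For $\omega=e(\pm1/3)$ and $i\geq0$ let
\[
u_{i,\omega}(j,k)=\Big(y\frac{d}{dy}\Big)^i\big[(1+y)^jy^{-k}\big]\Big|_{y=\omega}.
\]
These arrays obey Pascal's rule and satisfy $\mathsf Bu_{i,\omega}=-u_{i+1,\omega}$. On each row, those with $i<M$ form a basis of the solutions of $\mathsf D^Mu=0$. By Claim 1 and Pascal's rule, $w=\sum_{\omega}\sum_{i<M}a_{i,\omega}u_{i,\omega}$ on $Q_{0.9R}$. It suffices to show that $a_{0,\omega}=0$.

The array $u_{i,\omega}$ is $(1+\omega)^j\omega^{-k}$ times a polynomial of degree $i$ in $(j,k)$, which vanishes at the origin if $i\geq1$. Also $(1+\omega)^6=1$. So, for $b\in\{0,1\}$, on the class $(j,k)\equiv(0,b)\pmod6$ the array $w$ is a polynomial $P_b$ of degree less than $M$, with $P_b(0,0)=\sum_\omega\omega^{-b}a_{0,\omega}$. Put $N=(6^MM!)^2$. Lagrange interpolation on an $M\times M$ grid shows that $NP_b$ has integer coefficients and that $|NP_b(0,0)|\leq e^{C\log^2n}$.

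For each prime $5\leq\ell\leq R/10$, this class contains a point of $Q_{0.9R}$ with both coordinates divisible by $\ell$. At that point $\ell$ divides $w=\mathsf Bz$, so $\ell$ divides $NP_b(0,0)$. The product of these primes is at least $e^{cR}$ by Chebyshev's estimate. Hence $P_0(0,0)=P_1(0,0)=0$, which proves the claim.

\medskip
The array $z-u$ obeys Pascal's rule and is annihilated by $\mathsf B$. So $(z-u)/h$ has the same value at a vertex and at its children, and equals a constant $\zeta$ on $Q_{0.85R}$. On $Q_{0.8R}$ we obtain
\[
\zeta\,\mathsf D^Mh=\mathsf D^Mz\in\Z,\qquad |\xi-\zeta|\,h\leq|\xi-\zeta|\,\mathsf D^Mh=|\mathsf D^M\theta|\leq3^M.
\]
In particular $\zeta$ is rational. Since $h(j,k)$ grows exponentially with $j$, we get $|\xi-\zeta|h\leq1/n$ on $Q_{R/2}$.

Finally, let $d=2M$, $P(y)=(1+y+y^2)^M$ and $\partial_i=\frac1{i!}(d/dy)^i$. We have $\partial_dP=1$. Leibniz's rule applied to $P=(1+y)^{-j}\cdot P(1+y)^j$ gives
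\[
(1+y)^{j+d}=\sum_{i=0}^d\binom{-j}{i}(1+y)^{d-i}\,\partial_{d-i}\big[P(y)(1+y)^j\big].
\]
Thus $h(j+d,k)$ is an integer combination of the numbers $\mathsf D^Mh(j,k')$ with $|k'-k|\leq d$. It follows that $\zeta h\in\Z$ on $Q_{R/2}$.
\end{proof}

\subsection{Quiet vertices}
A vertex $(j,k)$ is \emph{balanced} if $\sqrt n\leq j\leq n$ and $|k/j-p|\leq n^{-1/8}$. Below such a vertex, the law of the next $3V$ digits agrees with $\mu_p$ up to a factor $1+o(1)$.

A path has an \emph{$\varepsilon$-hit} for $\xi$ at a level $i\equiv n\pmod2$ if $x_{i-1}\neq x_i$ and $\|\xi h(v_{i-2})\|\geq\varepsilon$. In that case $\chi_i(\xi)\leq\cos\pi\varepsilon$. A balanced vertex $v=(j,k)$ with $j\equiv n\pmod 2$ is \emph{$\varepsilon$-quiet} for $\xi$ if the $\PP_v$-probability of an $\varepsilon$-hit at some level of $(j-3V,j]$ is at most $\varepsilon$. Put
\[
\Omega(v)=\{(j-i,k-l):V\leq i\leq2V,\ |l-pi|\leq\kappa V\}.
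\]
The second half of the next proof is related to the blocking lines of \cite{AP}.

\begin{lemma}\label{lem:quiet}
There is $\varepsilon=\varepsilon(p,\gamma)>0$ such that, if $v$ is $\varepsilon$-quiet for $\xi$, then some $\zeta\in\Q$ satisfies $\zeta h\in\Z$ and $|\xi-\zeta|h\leq1/n$ on $\Omega(v)$.
\end{lemma}

\begin{proof}
Let $R=\lfloor V^{1/10}\rfloor$. To a vertex $u=(j',k')$ attach the box $Q_R(u)$ centered at $(j'-2R^2,k'-\lfloor2pR^2\rfloor)$. Call $u$ \emph{free} if $\|\xi h\|<1/3$ on this box. If $u$ is not free, Pascal's rule gives a vertex of $Q_{R+1}(u)$, with level congruent to $n$ modulo $2$, where $\|\xi h\|\geq1/6$. By the local limit theorem, a path from $u$ then has a $1/6$-hit within $4R^2$ levels with probability at least $c/R$.

Inspect the path from $v$ every $4R^2$ levels, down to depth $V/4$. There are at least $cR^8$ inspections, so the probability of meeting neither a free vertex nor a $1/6$-hit is $o(1)$. Take $\varepsilon<1/6$. With probability at least $1/2$ there is a first free inspected vertex, and it lies within $V^{2/3}$ of the line of slope $p$ through $v$. For at least one such vertex $u$,
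\begin{equation}\label{eq:fewhits}
\PP_u\big(\text{an $\varepsilon$-hit occurs above level }j-3V\big)\leq2\varepsilon.
\end{equation}
Let $\zeta$ be given by Lemma \ref{lem:box} for $Q_R(u)$. Let $\Gamma$ be the union of the cones below the middle row of $Q_{R/2}(u)$. Then $\Gamma\supset\Omega(v)$, and $|\xi-\zeta|h\leq1/n$ on $\Gamma$.

Suppose that $\zeta h$ is not integral on $\Omega(v)$. Let $j_1\geq j-2V$ be the highest level of $\Gamma$ where integrality fails. By Pascal's rule, $\zeta h(j_1,k)\equiv(-1)^k\beta\pmod1$ on that row of $\Gamma$, with $0<|\beta|\leq1/2$. The identity
\[
(j_1+1)h(j_1,k)=(j_1+1-k)h(j_1+1,k)
\]
shows that $(j_1+1)\beta\in\Z$, so $|\beta|\geq1/n$.

Let $m$ be the least integer greater than $20/\gamma$ with $j_1-m\equiv n\pmod2$. On row $j_1-m$ of $\Gamma$, the sequence $y(k)=(-1)^k\zeta h(j_1-m,k)$ has $m$th difference $\beta$ modulo one. So its $m$th difference with step $d$ is $d^m\beta$ modulo one. The least $d\geq1$ with $d^m|\beta|\geq2^{-m-1}$ satisfies $d^m|\beta|\leq1/2$ and $d\leq n^{1/m}=o(R)$. Hence one of $\|y(k)\|,\|y(k+d)\|,\ldots,\|y(k+md)\|$ is always at least $2^{-2m-1}$. Consequently $\|\xi h\|\geq2^{-2m-2}$ on a proportion at least $1/(2m+2)$ of any interval of this row of length at least $R/5$.

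Let $i\geq2R^2$ be the depth of this row below $u$. The interval of radius $\sqrt i/10$ around the line of slope $p$ through $u$ lies in $\Gamma$. A path from $u$ reaches each of its points, with two different last digits, with probability at least $c/\sqrt i$. So a $2^{-2m-2}$-hit has probability bounded below in terms of $p$ and $\gamma$. For small $\varepsilon$ this contradicts \eqref{eq:fewhits}.
\end{proof}

Fix this $\varepsilon$. The \emph{grid vertices} of a path are $v_n,v_{n-V},v_{n-2V},\ldots$. The path is \emph{regular down to level $m$} if $v_m,\ldots,v_n$ are balanced and, for $\ell\leq2V$, any $\ell$ consecutive digits among $x_{m+1},\ldots,x_n$ have sum within $\kappa V$ of $p\ell$.

\begin{lemma}\label{lem:count}
There is $c_0>0$ with the following property. For a path that is regular down to level $m$, let $N(\xi)$ be the number of grid vertices of level at least $m+3V$ that are not $\varepsilon$-quiet for $\xi$.
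\begin{enumerate}[label=\roman*)]
\item If $m\leq n-W$ and $1\leq|\xi|H_m\leq2Y^*$, then $N(\xi)\geq2c_0\log^2n$.
\item If $m\leq\sqrt n+2$, then either $N(\xi)\geq c_0\log n$ or $\|\xi\|h(v_m)\leq1/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a run of quiet grid vertices at levels $j',j'+V,\ldots,j$, with $j'\geq m+3V$. The sets $\Omega$ of two consecutive ones share a vertex of the path, so Lemma \ref{lem:quiet} gives the same $\zeta$ for the whole run. Thus $\zeta h\in\Z$ on the path between levels $j'-2V$ and $j-V$, and $|\xi-\zeta|h(v_{j-V})\leq1/n$. By Pascal's rule, applied row by row, $\zeta h\in\Z$ on the entire cone below $v_{j-V}$ down to level $j'-2V$.

i) Suppose that $j\leq m+W$. Then $\zeta\neq0$, since $|\xi|h(v_{j-V})\geq1$. The truncated cone contains a set $\{(J+a+b,k+a):0\leq a,b<s\}$ with $s=(j-j'+V)/2$. The classical Hankel determinant $\det[(J+a+b)!]=\prod_{a<s}a!\,(J+a)!$ gives
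\[
0<\det\big[h(J+a+b,k+a)\big]=\prod_{a<s}\frac{a!\,(J+a)!}{(k+a)!\,(J-k+a)!}\leq h(J,k)^s\Big(\frac{Cs}{J}\Big)^{s(s-1)/2}.
\]
This determinant times $\zeta^s$ is a nonzero integer, and $s\leq W\leq J^{1/2}$. Therefore
\[
n^{cs}\leq|\zeta|h(J,k)\leq|\zeta|h(v_{j-V})\leq e^{C(j-m)},
\]
that is, $j-j'+V\leq C(j-m)/\log n$. So, for a large $C'$ and for $V\log n\leq\ell\leq W/2$, the interval $(m+\ell,\,m+(1+C'/\log n)\ell]$ contains the level of a grid vertex that is not quiet. There are $c\log^2n$ disjoint intervals of this form.

ii) Suppose that all grid vertices with level in $[\ell,4\ell/q]\subset[2\sqrt n,n]$ are quiet. The truncated cone then contains a vertex $(J,0)$, of height one. So $\zeta\in\Z$ and $\|\xi\|h(v_m)\leq1/n$. There are $c\log n$ disjoint intervals of this form, which proves the alternative.
\end{proof}

\section{Non-concentration of the spectrum of a tower}\label{sec:main}

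From now on $p$ is admissible, and $f$ is as in Section \ref{sec:prel} with $\int f\,d\mu_p=0$.

\begin{theorem}\label{thm:main}
There are $\alpha=\alpha(p)\in(0,1)$ and $C=C(p,f)$ with the following property. If $v$ is a central vertex of level $n\geq n_0$, $1\leq K\leq n$, and $\Lambda\subset\R/\Z$ is $K/h(v)$-separated, then
\[
\sum_{\xi\in\Lambda}|\varphi_v(\xi)|^2\leq CK^{-\alpha}.
\]
\end{theorem}

We follow all the frequencies down one random path and stop each of them once it has produced enough cancellation. Two frequencies cannot both survive to a level at which the tower no longer distinguishes them. The large sieve therefore applies to the survivors at every level.

\begin{proof}
By \eqref{eq:sieve} we may assume that $K$, and hence $n$, is large. The exponent $\gamma$ of Section \ref{sec:arith} is chosen at the end. The constants $c_1,c_2,c_3$ below depend only on $p$.

Put $j_i=n-2i$, and let $i_*$ be the last index with $j_i\geq\sqrt n$. Let $m_*=\lfloor c_1\log n\rfloor$, with $c_1$ so small that $(Y^*)^{m_*}\leq n^{1/4}$. Let $i_0=\lfloor c_2\log K\rfloor\leq m_*$, with $c_2$ so small that $\Lambda$ is $1/H_{j_i}$-separated for all $i\leq i_0$ and all paths. Put
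\[
m(i)=\min(\max(i,i_0),m_*).
\]

For $i_0\leq i\leq W$, let $G_i$ be the event that the $2m(i)$ digits following $x_{j_i}$ form a $\rho$-good word. These digits have the law $\mu_p$ up to a factor $2$, so $\PP_v(G_i^c)\leq2e^{-\rho m(i)}$. With $Y_l$ computed from this word, we have
\[
H_{j_{i-l}}/H_{j_i}=Y_1\cdots Y_l\,\big(1+O(ln^{-1/3})\big)\qquad(l\leq m(i)).
\]
So, on $G_i$, every real $\eta$ with $1\leq|\eta|H_{j_i}\leq2Y^*$ satisfies
\begin{equation}\label{eq:good}
\#\{l<i:\|\eta H_{j_l}\|\geq\rho/2\}\geq\rho\,m(i).
\end{equation}

For $\xi\in\Lambda$ let $\tau(\xi)=j_i$, where $i$ is the first index at which one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The path is not regular down to level $j_i$, or $i_0\leq i\leq W$ and $G_i$ fails.
\item $i\leq W$ and $\#\{l<i:\|\xi H_{j_l}\|\geq\rho/4\}\geq\rho\,m(i)/2$.
\item At least $c_0\log^2n$ grid vertices of level at least $j_i+3V$ are not $\varepsilon/2$-quiet for $\xi$.
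\item $i=i_*$.
\end{enumerate}
This is a stopping level. The \emph{reason} for stopping is the first item that applies.

\medskip\noindent\underline{Claim:} For every path and every $i\leq i_*$, the set $\{\xi\in\Lambda:\tau(\xi)\leq j_i\}$ is $1/H_{j_i}$-separated.

Suppose that two distinct points $\xi,\xi'$ of this set satisfy $\eta H_{j_i}<1$, where $\eta=\|\xi-\xi'\|$. Let $i'<i$ be the last index with $\eta H_{j_{i'}}\geq1$. Then $i'\geq i_0$, neither point has stopped at $i'$, and $\eta H_{j_{i'}}\leq2Y^*$.

If $i'\leq W$, then \eqref{eq:good} and the triangle inequality show that (b) holds at $i'$ for $\xi$ or for $\xi'$. If $i'>W$, we apply Lemma \ref{lem:count} i) to $\eta$. A vertex that is $\varepsilon/2$-quiet for both $\xi$ and $\xi'$ is $\varepsilon$-quiet for $\eta$, so (c) holds at $i'$ for one of the two points. Both cases are impossible, and the claim follows.

\medskip
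We now split the expectation in Lemma \ref{lem:swap} i) according to the index $i$ and the reason for stopping. For any events $E(\xi)\subset\{\tau(\xi)=j_i\}$, the Cauchy-Schwarz inequality, the claim and \eqref{eq:sieve} give
\begin{equation}\label{eq:piece}
\sum_{\xi\in\Lambda}\Big(\E_v\big[\Pi_{j_i}(\xi)\,|\varphi_{v_{j_i}}(\xi)|\,;E(\xi)\big]\Big)^2\leq2\max_{\xi\in\Lambda}\E_v\big[\Pi_{j_i}(\xi)\,;E(\xi)\big].
\end{equation}
We bound the right-hand side for each reason.

By Hoeffding's inequality for sampling without replacement \cite{Ho}, regularity fails with probability $O(n^{-10})$. So reason (a) gives $O(n^{-10})$, plus $O(e^{-\rho m(i)})$ when $i\leq W$.

For (b), apply Lemma \ref{lem:swap} ii) to the steps with $\|\xi H_{j_l}\|\geq\rho/4$. This gives $O(e^{-c_3m(i)})$, and we may assume $c_3\leq\rho$.

For (c), consider the $3V$ levels below a grid vertex that is not $\varepsilon/2$-quiet. The product of the $\chi_j$ over them has conditional expectation at most $1-c$. Split the grid into three progressions of step $3V$, so that these ranges are disjoint within each progression. Lemma \ref{lem:swap} ii) gives $O(e^{-c\log^2n})$.

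For (d), use Lemma \ref{lem:count} ii). Its first alternative gives $O(n^{-c})$, by the argument used for (c). By the claim, its second alternative holds for at most one $\xi$ on each path. For that $\xi$ and $u=v_{j_{i_*}}$ we have
\[
|\varphi_u(\xi)|\leq|\E_uf|+2\pi/n\leq Cn^{-1/8},
\]
because $u$ is balanced and $f$ has mean zero. So this last part has $\ell^1(\Lambda)$ norm $O(n^{-1/8})$.

Adding the $\ell^2(\Lambda)$ norms of all the parts, we obtain
\[
\Big(\sum_{\xi\in\Lambda}|\varphi_v(\xi)|^2\Big)^{1/2}\leq C\Big((i_0+1)e^{-c_3i_0/2}+We^{-c_3m_*/2}+n^{-c}\Big).
\]
Choose $\gamma<\min(1/20,c_1c_3/8)$. Since $K\leq n$, each term is bounded by a constant times a negative power of $K$.
\end{proof}

The estimate passes to coarser frequency scales as follows.

\begin{corollary}\label{cor:coarse}
Let $d,K\geq1$. Suppose that the tower $v$ is a concatenation of central towers $u_l$, of levels at least $\max(K,n_0)$ and heights in $[\kappa Kd,Kd]$. Let $E$ be the $1/(Kd)$-neighborhood of a $1/(2d)$-separated set $\Lambda\subset\R/\Z$. Then
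\[
\int_E|F_v|^2\leq CK^{-\alpha}h(v).
\]
\end{corollary}

\begin{proof}
We may assume that $K$ is large. Let $N=\lfloor Kd/4\rfloor$ and $\psi(\eta)=|N^{-1}\sum_{0\leq r<N}e(r\eta)|^2$. Then $\psi\geq1/2$ for $|\eta|\leq1/(Kd)$, and $\int\psi=1/N$. After convolution with an interval of length $N$, the supports of the pieces of $f_v$ have bounded overlap. So Plancherel's identity gives
\[
\int\psi(\eta)|F_v(\xi+\eta)|^2d\eta\leq C\sum_l\int\psi(\eta)|F_{u_l}(\xi+\eta)|^2d\eta.
\]
Sum over $\xi\in\Lambda$ and apply Theorem \ref{thm:main} to $u_l$ and $\Lambda+\eta$, which is $\kappa K/(2h(u_l))$-separated. The result is at most $CK^{-\alpha}\sum_lh(u_l)^2/N\leq CK^{-\alpha}h(v)$.
\end{proof}

\section{Mixing}\label{sec:mixing}

In a tower somewhat taller than $t$, the correlation at time $t$ is a sum of correlations between much smaller towers, at various offsets. We show that for most choices of the tall tower these offsets are well spread. Theorem \ref{thm:main} then gives cancellation.

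\subsection{The self-similar subdivision}
The \emph{$p$-subdivision} of an interval splits it into a left and a right child, in the proportion $q:p$, and repeats this in each child. The resulting intervals $I_w$ are called \emph{tiles}, and are indexed by words, with $0$ for left and $1$ for right. For the unit interval write $I_w=[a_w,a_w+P(w)]$, where $P(w)=\mu_p[w]$. Let $\cW_\Delta$ be the set of minimal words of even length with $P(w)\leq\Delta$. Their tiles partition $[0,1]$ and have length comparable to $\Delta$.

\begin{lemma}\label{lem:energy}
There is $b=b(p)\in(0,1)$ such that, for small $\Delta$ and $K=\Delta^{-b}$, at most $C\Delta^{-3}K^{-1}$ quadruples of words of $\cW_\Delta$ satisfy
\begin{equation}\label{eq:quad}
|(a_{w_1}-a_{w_2})-(a_{w_3}-a_{w_4})|\leq2\Delta/K.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu(\xi)=\sum_{w\in\cW_\Delta}P(w)e(\xi a_w)$. We first show that $|\nu(\xi)|\leq C\Delta^{c}$ for $\Delta^{-1/2}\leq|\xi|\leq K/\Delta$, with $c$ independent of $b$ when $b$ is small.

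Choose digits independently with law $\mu_p$, and let $L_i$ be $pq$ times the weight $P$ of the first $2i$ digits. After this prefix, the continuations $01$ and $10$ give congruent tiles that differ by the translation $L_i$. So, as in Lemma \ref{lem:swap}, $|\nu(\xi)|$ is bounded by the expectation of a product of factors in $[0,1]$. Each index $i$ with $\|\xi L_i\|\geq\rho$ that occurs before $\cW_\Delta$ is reached contributes a factor of conditional expectation at most $1-c$.

Let $l$ be the last index with $|\xi|L_l\geq1$. Then $l\geq c\log(1/\Delta)$. Apply admissibility to the first $l$ pairs, read backwards, and sum over the possible values of $l$. Outside an event of probability $C\Delta^c$, at least $\rho l$ indices $i<l$ satisfy $\|\xi L_i\|\geq\rho$. Only $O(\log K)$ of them can occur after $\cW_\Delta$ is reached. This proves the bound when $b$ is small.

For $|\xi|\leq\Delta^{-1/2}$, comparison with Lebesgue measure gives $|\nu(\xi)|\leq C/(1+|\xi|)$. Since the $a_w$ are $c\Delta$-separated, $\int_{|\xi|\leq K/\Delta}|\nu|^2\leq CK$. Hence
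\[
\int_{|\xi|\leq K/\Delta}|\nu|^4\leq C+C\Delta^{2c}K\leq C
\]
for small $b$. By the Fej\'er kernel bound, the quadruples in \eqref{eq:quad} have total weight at most $C\Delta/K$. Each has weight at least $c\Delta^4$.
\end{proof}

\subsection{The distribution of tower heights}
The next lemma says that few typical towers have nearly the same height.

\begin{lemma}\label{lem:heights}
Let $\cV$ be a set of vertices $(j,k)$ with $|j-n|+|k-pj|\leq C\sqrt n\log n$, whose heights are within a bounded factor of each other. For $\epsilon\geq n^{-1/2}$, at most $\epsilon n\log^Cn$ pairs $v,v'\in\cV$ satisfy $|\log h(v)-\log h(v')|\leq\epsilon$.
\end{lemma}

\begin{proof}
Use the numbers of ones and zeros as coordinates. In the given region, the gradient of $\log h$ is $(\log\frac1p,\log\frac1q)+O(n^{-1/2}\log n)$. So every difference $d=(d_1,d_2)$ of elements of $\cV$ satisfies
\[
d_1\log\tfrac1p+d_2\log\tfrac1q=O(1+|d|n^{-1/2}\log n)=O(\log^2n).
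\]
Thus each annulus $s\leq|d|<s+1$ contains $O(\log^2n)$ differences. Moreover $|qd_1-pd_2|\geq c|d|$: this follows from the last display when $|d|$ is large, and from the irrationality of $p$ when $|d|$ is bounded. By Stirling's formula, the Hessian of $\log h$ is
\[
(d,d')\mapsto-\frac{(qd_1-pd_2)(qd_1'-pd_2')}{pqn}+o\Big(\frac{|d||d'|}{n}\Big).
\]
Fix $d\neq0$ and put $\Phi(v)=\log h(v+d)-\log h(v)$. It follows that $|\Phi(v)-\Phi(v')|\geq c|d||v-v'|/n$ for $v,v'\in\cV$. So $|\Phi|\leq\epsilon$ at no more than $C(1+\epsilon n/|d|)\log^2n$ points of $\cV$. Sum over $d$, and add the $O(\sqrt n\log^3n)$ diagonal pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $f,g$ are real and bounded by one, that $\int f\,d\mu_p=0$, and that $t$ is large. Put
\[
n=\Big\lfloor\frac{\log t}{-p\log p-q\log q}\Big\rfloor,\qquad\Delta=n^{-1/10},\qquad K=\Delta^{-b},\qquad B=K^{\alpha/2}.
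\]
Let $v(x)$ be the last vertex of the path of $x$ with height at most $Bt$. Outside a set of measure $O(n^{-10})$, it belongs to a set $\cV$ as in Lemma \ref{lem:heights}, whose heights are comparable to $Bt$. The event $\{v(x)=(j,k)\}$ depends only on $v_j$ and $x_{j+1}$, so the floor of $x$ is uniformly distributed on it. Therefore
\begin{equation}\label{eq:corr}
\int f\circ T^t\cdot g\,d\mu_p=\sum_{v\in\cV}\mu_p(v(x)=v)\,\Gamma_v+O(1/B),\qquad\Gamma_v=\frac1{h(v)}\sum_rf_v(r+t)g_v(r).
\end{equation}

Fix $v\in\cV$ and write $h=h(v)$. Each $w\in\cW_\Delta$, read from the top digit downwards, determines a central subtower of $v$. Its height is comparable to $h\Delta$, and it starts at a floor $s_w=h(a_w+O(n^{-1/3}))$. Only $O(\log^2n)$ different vertices occur.

Partition $[0,1]$ into cells $J$ of length about $\Delta$. Let $N(J)$ count the quadruples in \eqref{eq:quad} for which $a_{w_1}-a_{w_2}$ is within $3\Delta$ of $J$. By Lemma \ref{lem:energy},
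\begin{equation}\label{eq:cells}
\sum_JN(J)\leq C\Delta^{-3}K^{-1}.
\end{equation}
Let $J$ be the cell of $t/h$, and fix two vertices $u,u'$. Consider the pairs $(w_1,w_2)$ of subtowers with these vertices and with $|t+s_{w_2}-s_{w_1}|\leq2h\Delta$. Let $S$ be the multiset of their offsets $t+s_{w_2}-s_{w_1}$. The contribution of $(u,u')$ to $h\Gamma_v$ is
\[
\Sigma=\sum_{s\in S}\sum_rf_u(r+s)g_{u'}(r),
\]
and the Cauchy-Schwarz inequality and Plancherel's identity give
\[
|\Sigma|^2\leq Ch\Delta\int\Big|\sum_{s\in S}e(s\xi)\Big|^2|F_u(\xi)|^2d\xi.
\]
Cut the circle into arcs of length about $K/(h\Delta)$. At most $N(J)$ pairs of elements of $S$ are within $h\Delta/K$ of each other. So, by the Fej\'er kernel bound, the integral of $|\sum_se(s\xi)|^2$ over any arc is at most $CKN(J)/(h\Delta)$. By Theorem \ref{thm:main}, the maxima of $|F_u|^2$ over the arcs add up to at most $C(h\Delta)^2K^{-\alpha}$. Summing over $u$ and $u'$, we get
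\[
|\Gamma_v|\leq CK^{-\alpha/2}\big(\Delta^2KN(J)\big)^{1/2}\log^4n.
\]

Let $m_J$ be the probability that $v(x)\in\cV$ and $t/h(v(x))\in J$. Each vertex of $\cV$ has probability at most $Cn^{-1/2}$. Lemma \ref{lem:heights} with $\epsilon=CB\Delta$ thus gives $\sum_Jm_J^2\leq B\Delta\log^Cn$. By \eqref{eq:cells} and the Cauchy-Schwarz inequality, the sum in \eqref{eq:corr} has modulus at most
\[
K^{-\alpha/2}B^{1/2}\log^Cn=K^{-\alpha/4}\log^Cn.
\]
This proves the estimate. Mixing follows by density.
\end{proof}

\section{Joinings}\label{sec:joinings}

As in the proof of minimal self-joinings for Chacon's map \cite{JRS}, we study how the towers of a generic pair of points overlap. The \emph{split point} of a tile $I_w$ is the common endpoint of its two children. We say that this point has depth $|w|$.

Let $I$ and $I'$ be intervals with overlapping interiors, carrying the $p$-subdivision and the $p'$-subdivision respectively. For small $\Delta$, partition each of them into maximal tiles of length at most $\Delta$. These have length at least $c_*\Delta$, where $c_*=\min(p,q,p',1-p')$. A \emph{large overlap} is a pair of such tiles, one from each partition, whose intersection has length at least $c_*^2\Delta/3$. Every tile of the first partition contained in $I\cap I'$ belongs to a large overlap. The \emph{offset} of the pair is the left endpoint of the second tile minus that of the first. We say that $(I,I')$ has \emph{few offsets} if, for some $C$ and all small $\Delta$, the large overlaps have at most $\log^C(1/\Delta)$ different offsets.

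\subsection{Subdivisions with few offsets}

\begin{lemma}\label{lem:rigid}
If $p$ is transcendental and $(I,I')$ has few offsets, then $p'=p$. Moreover, the two subdivisions have the same tiles in the interior of $I\cap I'$, and each of these tiles has the same parent in both.
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field generated by $p$, $p'$ and the endpoints of $I$ and $I'$. There is an embedding $\iota\colon\mathbb F\to\mathbb C$ such that $\tilde p=\iota(p)\in(0,p)$ and $\tilde p'=\iota(p')\in(0,1)$. Indeed, if $p,p'$ are algebraically independent, we may keep $p'$ fixed. Otherwise we move $(p,p')$ slightly along its irreducible curve over $\Q$, by the implicit function theorem, to a real point with smaller transcendental first coordinate. In both cases the embedding of $\Q(p,p')$ extends to $\mathbb F$.

Let $m$ be the probability measure on $I$ that divides the mass of each tile between its children in the proportion $(1-\tilde p):\tilde p$. Define $m'$ on $I'$ in the same way from $\tilde p'$. The function
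\[
\Theta(z)=\iota(\min I)+\iota(|I|)\,m([\min I,z])
\]
is H\"older continuous and agrees with $\iota$ at the endpoints of tiles. Define $\Theta'$ likewise. Every value of $\Theta'-\Theta$ on $I\cap I'$ is within $C\Delta^c$ of the image under $\iota$ of an offset. So the connected set of these values is covered by $\log^C(1/\Delta)$ discs of radius $C\Delta^c$, for all small $\Delta$. It is therefore a point, and $m$ is a positive multiple of $m'$ on $I\cap I'$.

Let $d=\log(1-\tilde p)/\log q\in(0,1)$ and $\theta=\tilde p/p^d\in(0,1)$. If $w$ has $|w|_1$ ones, then $m(I_w)/|I_w|^d$ is proportional to $\theta^{|w|_1}$. Hence, on any subinterval, $d$ is the largest exponent for which $m(J)\leq C|J|^d$ for all intervals $J$. Consider the upper right density
\[
D(z)=\limsup_{s\downarrow0}m([z,z+s])/s^d.
\]
By self-similarity, it is a fixed positive multiple of $\theta^{|w|_1}$ at the split point of $I_w$. It vanishes at the other interior points, since the small tiles near such a point have arbitrarily many ones.

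If $\tilde p'=p'$, then $m'$ is proportional to Lebesgue measure, which is impossible. If $\tilde p'>p'$, the mirror image of this description applies to $m'$. Its exponent must be $d$, and its upper right density vanishes everywhere, which is again impossible. So $\tilde p'<p'$ and the exponents agree.

Comparing densities, the two subdivisions have the same split points in the interior of $I\cap I'$. If such a point splits $I_w$ and $I'_{w'}$, then $|w'|_1$ is a fixed increasing affine function of $|w|_1$. Both quantities take all large integer values, so the slope is one. The mirror argument, with an embedding such that $\tilde p>p$, shows that the numbers of zeros also differ by a constant. Hence the two depths differ by a constant.

An interval between two split points is a tile exactly when every split point in its interior is deeper than both endpoints. So the tiles coincide, and $p'=p$. A tile is a right child exactly when its left endpoint is deeper than its right endpoint. So the parents coincide too.
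\end{proof}

\subsection{Offsets in a non-product joining}
An \emph{$r$-tree} in a set $S\subset\R$ is a family of subsets $S_w\subset S$, indexed by the binary words of length at most $r$, with the following properties. If $|w|=r$, then $S_w$ is a point. If $|w|<r$, then $S_w$ is the disjoint union of $S_{w0}$ and $S_{w1}$, and these two sets have diameter at most $\operatorname{dist}(S_{w0},S_{w1})/r$.

\begin{lemma}\label{lem:tree}
Suppose that the positive differences of a finite set $S$ lie in $N\geq1$ dyadic intervals $[2^i,2^{i+1})$. If $|S|\geq(12rN)^r$, then $S$ contains an $r$-tree.
\end{lemma}

\begin{proof}
By induction, it suffices to show that a subset with at least $12rNs$ points contains two disjoint sets of at least $s$ points each, whose diameters are at most $1/r$ times their distance. Suppose not. Cut its convex hull, of length $L$, into $10r$ equal intervals, and discard those with fewer than $s$ points. Any two remaining intervals are at distance less than $L/10$. So we have removed at most $10rs$ points and at least halved the diameter. This can be repeated at most $N$ times before at most one point is left, a contradiction.
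\end{proof}

Let $\lambda$ be as in Theorem \ref{thm:B}. There are real cylinder functions $f,g$, bounded by one, with $\int f\,d\mu_p=0$ and $\beta=\int f\otimes g\,d\lambda>0$.

An \emph{$x$-tile} is an interval of times during which the orbit of $x$ climbs a full tower. Let $J_j$ be the one of level $j$ that contains $0$. By the Borel-Cantelli lemma, almost every $x$ satisfies, for large $j$,
\[
|k_j/j-p|\leq j^{-2/5},\qquad J_j\supset[-|J_j|/j^2,\,|J_j|/j^2].
\]
Fix a pair $(x,y)$ such that $x$ has these properties, $y$ has them for $p'$, and the forward and backward Birkhoff averages of $f\otimes g$ converge to $\beta$.

For fixed $A$ and large $M$, an $x$-tile of length in $[M/A,AM]$ that meets $[-AM,AM]$ lies $O(\log j)$ levels below some $J_j$ with $j$ large. So it is central, and splits in a proportion tending to $q:p$. By a diagonal argument, every sequence $M_i\to\infty$ has a subsequence along which the $x$-tiles, divided by $M_i$, converge to a family $\cT$ of intervals covering $\R$. Any two members are nested or have disjoint interiors. Each member has a parent, and its descendants form its $p$-subdivision. We may assume that the $y$-tiles converge in the same way to a family $\cT'$, and we call $(\cT,\cT')$ a \emph{limit pair}.

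The next proof uses the tree of offsets in the manner of Dolgopyat's method, as in \cite{DJ}.

\begin{lemma}\label{lem:few}
Let $(\cT,\cT')$ be a limit pair. If $I\in\cT$ and $I'\in\cT'$ have overlapping interiors, then $(I,I')$ has few offsets.
\end{lemma}

\begin{proof}
Constants here may depend on $f$, $\beta$, $p$, $p'$, $I$ and $I'$, but not on $\Delta$ or on the large integer $r$, which is chosen at the end. Put $R=\log(1/\Delta)$. Group the large overlaps according to the numbers of zeros and ones in their two words. Subdivide further, so that the offsets in each group lie in an interval of length $\Delta/r$. There are $O(rR^4)$ groups. Let $S$ be the set of offsets of one group.

Differences of elements of $S$ are integer combinations of the $O(R)$ numbers $|I|p^l$ and $|I'|p'^{\,l}$, $l\leq CR$, with coefficients bounded by $e^{CR}$. By Cramer's rule, any $C'R$ of these differences satisfy a nontrivial integer relation with coefficients at most $e^{CR^2}$. So they cannot form an increasing sequence with all successive ratios larger than $e^{C'R^2}$. It follows that the positive differences lie in $O(R^3)$ dyadic intervals. By Lemma \ref{lem:tree}, it suffices to show that $S$ contains no $r$-tree.

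Suppose that it does, and go back to the scale $M_i$ with $i$ large. The overlaps of the group come from copies of one central tower $u$ in the orbit of $x$ and of one tower $u'$ in the orbit of $y$, of comparable heights. The tree gives sets $S_w$ of integer offsets, with the same separation property up to a factor $2$. By the convergence of the Birkhoff averages, each of these offsets $s$ satisfies
\begin{equation}\label{eq:generic}
\sum_lf_u(l+s)g_{u'}(l)\geq c\,h(u).
\end{equation}
Let $\sigma$ be the measure $|F_u|^2d\xi/h(u)$, of mass at most one. Let $\psi_w(\xi)$ be the average of $e(s\xi)$ over $s\in S_w$. Averaging \eqref{eq:generic} over $S_w$ and using the Cauchy-Schwarz inequality gives $\|\psi_w\|_{L^2(\sigma)}\geq\beta'$ for every $w$, where $\beta'>0$ is a constant.

Since $\psi_w=(\psi_{w0}+\psi_{w1})/2$, the parallelogram law gives
\[
\sum_{|w|<r}2^{-|w|}\,\|\psi_{w0}-\psi_{w1}\|^2_{L^2(\sigma)}\leq4.
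\]
So $\|\psi_{w0}-\psi_{w1}\|^2_{L^2(\sigma)}\leq4/r$ for some $w$. For large $r$, the set
\[
E=\{\xi:|\psi_{w0}(\xi)|\geq\beta'/2,\ |\psi_{w0}(\xi)-\psi_{w1}(\xi)|\leq r^{-1/4}\}
\]
then has $\sigma(E)\geq\beta'^2/2$.

Pick $s_0\in S_{w0}$ and $s_1\in S_{w1}$, and put $d=|s_1-s_0|$. The functions $e(-s_0\xi)\psi_{w0}(\xi)$ and $e(-s_1\xi)\psi_{w1}(\xi)$ are $Cd/r$-Lipschitz. So any $\xi,\xi'\in E$ at distance at most $1/(2d)$ satisfy $|e(d(\xi-\xi'))-1|\leq Cr^{-1/4}$. Their distance is then at most $1/(Kd)$, where $K=cr^{1/4}$. Hence $E$ lies in the $1/(Kd)$-neighborhood of a $1/(2d)$-separated set.

As $d\leq Ch(u)/r$, we have $Kd\leq h(u)$. As $d/M_i$ tends to a positive limit, the maximal subtowers of $u$ of height at most $Kd$ are central for large $i$. Corollary \ref{cor:coarse} gives $\sigma(E)\leq Cr^{-\alpha/4}$, a contradiction for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
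Lemmas \ref{lem:few} and \ref{lem:rigid} give $p'=p$. We show that $\cT=\cT'$ for every limit pair.

Call the union of a tile and all its ancestors a \emph{component}. Components are unbounded intervals with disjoint interiors, so each family has either the single component $\R$ or two complementary half-lines. Let $U$ and $U'$ be the components that contain a neighborhood of $+\infty$. By the two lemmas, the tiles in the interior of $U\cap U'$, and their parents, are common to both families. If $U\cap U'=[z,\infty)$, then one of the components, say $U$, equals $[z,\infty)$. Its tiles that start at $z$ are parents of interior tiles, so they belong to $\cT'$. They are arbitrarily long, so $U'=U$. In all cases $U=U'$ and the families agree there. The same holds at $-\infty$, so $\cT=\cT'$.

It follows that for every large $j$ there is a $y$-tile $J_j'$ whose endpoints are within $o(|J_j|)$ of those of $J_j$. It is unique, because distinct tiles of comparable length differ by a definite proportion of that length. By uniqueness, $J'_j$ is a child of $J'_{j+1}$, on the same side as $J_j$ is in $J_{j+1}$.

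So there are a point $y'$ in the orbit of $y$ and an integer $l$ such that, for all large $j$, $J_j'$ is a copy of the tower $v_{j+l}(y')$ and $y'_{j+l}=x_j$. The numbers of ones and zeros of $v_{j+l}(y')$ then exceed those of $v_j(x)$ by fixed integers $l_1$ and $l_0$. Thus
\[
1=\lim_{j\to\infty}|J'_j|/|J_j|=p^{-l_1}q^{-l_0}.
\]
Since $p$ is transcendental, $l_0=l_1=0$. So $x$ and $y'$ lie in the same tower and have the same later coordinates, and $y$ is in the orbit of $x$. This holds for $\lambda$-almost every pair. By ergodicity, $\lambda$ is carried by the graph of a single power of $T$.
\end{proof}

\section{Open questions}

\textbf{Exceptional parameters:} Does Theorem \ref{thm:B} hold for every $p$? For $p=1/2$ the subdivision is periodic and Lemma \ref{lem:rigid} fails, so the corrections to self-similarity described in \cite{JRV} would have to be used.

\textbf{Higher order joinings:} Does the Pascal adic transformation have minimal self-joinings of all orders for admissible $p$?

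\textbf{Decay of correlations:} What is the best exponent in Theorem \ref{thm:A}? About $\sqrt{\log t}$ towers share the mass at time scale $t$, and each is correlated with itself at its own return times. This suggests that the exponent cannot exceed $1/2$.

\textbf{Other directive sequences:} Is there an analogue of Theorem \ref{thm:main} for general $\cS$-adic subshifts whose mass is spread over a growing number of towers? It would be a step toward the mixing criterion asked for in \cite{DMR}.

\begin{thebibliography}{99}
\bibitem{AP} T. Adams and K. Petersen, \emph{Binomial-coefficient multiples of irrationals}, Monatsh. Math. 125 (1998).
\bibitem{BS} A. Bufetov and B. Solomyak, \emph{On the modulus of continuity for spectral measures in substitution dynamics}, Adv. Math. 260 (2014).
\bibitem{Cr} D. Creutz, \emph{Measure-theoretically mixing subshifts of minimal word complexity}, Trans. Amer. Math. Soc. 379 (2026).
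\bibitem{Da} A. Danilenko, \emph{Actions of finite rank: weak rational ergodicity and partial rigidity}, Ergodic Theory Dynam. Systems 36 (2016).
\bibitem{DK} F. M. Dekking and M. Keane, \emph{Mixing properties of substitutions}, Z. Wahrsch. Verw. Gebiete 42 (1978).
\bibitem{JRS} A. del Junco, M. Rahe and L. Swanson, \emph{Chacon's automorphism has minimal self joinings}, J. Analyse Math. 37 (1980).
\bibitem{DMR} S. Donoso, A. Maass and T. Radi\'c, \emph{On partial rigidity of $\cS$-adic subshifts}, arXiv preprint (2023).
\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE 11 (2018).
\bibitem{Er} P. Erd\H os, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940).
\bibitem{HIK} A. Hajian, Y. Ito and S. Kakutani, \emph{Invariant measures and orbits of dissipative transformations}, Adv. Math. 9 (1972).
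\bibitem{Ho} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).
\bibitem{JR} \'E. Janvresse and T. de la Rue, \emph{The Pascal adic transformation is loosely Bernoulli}, Ann. Inst. H. Poincar\'e Probab. Statist. 40 (2004).
\bibitem{JRV} \'E. Janvresse, T. de la Rue and Y. Velenik, \emph{Self-similar corrections to the ergodic theorem for the Pascal-adic transformation}, Stoch. Dyn. 5 (2005).
\bibitem{Kah} J.-P. Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France 25 (1971).
\bibitem{Kan} D. Kane, \emph{Weak mixing of a transformation similar to Pascal}, Colloq. Math. 108 (2007).
\bibitem{Kat} A. Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. 35 (1980).
\bibitem{Ki} J. King, \emph{Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math. 51 (1988).
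\bibitem{LSV} D. Lind, K. Schmidt and E. Verbitskiy, \emph{Homoclinic points, atoral polynomials, and periodic points of algebraic $\Z^d$-actions}, Ergodic Theory Dynam. Systems 33 (2013).
\bibitem{MP} X. M\'ela and K. Petersen, \emph{Dynamical properties of the Pascal adic transformation}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem{Mo} H. Montgomery, \emph{The analytic principle of the large sieve}, Bull. Amer. Math. Soc. 84 (1978).
\bibitem{Ra} T. Radi\'c, \emph{Partial rigidity and $q$-additive functions}, arXiv:2610.32445.
\bibitem{Ru} D. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. 35 (1979).
\bibitem{V1} A. Vershik, \emph{Uniform algebraic approximation of shift and multiplication operators}, Dokl. Akad. Nauk SSSR 259 (1981).
\bibitem{V2} A. Vershik, \emph{The Pascal automorphism has a continuous spectrum}, Funct. Anal. Appl. 45 (2011).
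\bibitem{V3} A. Vershik, \emph{Asymptotic theory of path spaces of graded graphs and its applications}, arXiv:1604.03022.
\end{thebibliography}

\end{document}
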